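\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm, hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\FP}{\mathrm{FP}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Nov}{Nov}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Fibered subgroups of Bianchi groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Bianchi orbifold has a cover which fibers over the circle and whose degree is at most quasi-polynomial in the discriminant. This follows from Chu's special subgroups and an effective form of the virtual fibering theorems of Agol, Kielak and Fisher: for subgroups of a fixed right-angled Artin group, the index needed in order to fiber is quasi-polynomial in the size of a presentation. The same kind of bound holds for all non-compact arithmetic hyperbolic 3-orbifolds, for a family of cocompact arithmetic Kleinian groups, and for algebraic fibrations in higher dimensions.
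\end{abstract}

\maketitle

\section{Introduction}

Thurston asked whether every hyperbolic 3-manifold of finite volume is finitely covered by a surface bundle over the circle. The answer is yes, and the proof has two halves. First, the fundamental group has a finite-index subgroup which is \emph{special}, in the sense that it embeds in a right-angled Artin group (RAAG) \cite{Ag13,Wise}. Second, Agol's criterion \cite{Ag08} produces a further finite cover which fibers. Kielak \cite{KiRFRS} extended the second half to groups: a finitely generated nontrivial subgroup of a RAAG virtually maps onto $\Z$ with finitely generated kernel if and only if its first $L^2$-Betti number vanishes. Fisher \cite{Fisher} proved the analogous statement for higher finiteness properties.

These theorems do not estimate the degree of the cover. For the Bianchi groups $\PSL(2,\mathcal{O}_m)$ the first half is due to Agol, Long and Reid \cite{ALR}, and Chu \cite{Chu} made it effective: a subgroup of index at most $120$ embeds in one fixed right-angled Coxeter group. DeBlois, Miller and Patel \cite{DMP} treat further arithmetic manifolds. Less is known about the second half. Agol and Stover \cite{AS} showed that for $m\not\equiv-1 \pmod 8$ a fibered cover occurs somewhere in a tower of congruence covers, and Kim and Sun \cite{KS} give lower bounds for degrees of fibered covers. This paper is about upper bounds.

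\begin{question}\label{ques: main}
Once a special subgroup is known, how much further must one go to reach a fibered subgroup?
\end{question}

We show that a quasi-polynomial index suffices.

\begin{theorem}\label{thm: main}
There is a constant $C$ such that, for every square-free positive integer $m$, the Bianchi orbifold $\H^3/\PSL(2,\mathcal{O}_m)$ has a manifold cover of degree at most
\[ \exp\big(C\log^{11}(m+2)\big) \]
which fibers over the circle.
\end{theorem}

\begin{cor}\label{cor: noncompact}
There is a constant $C$ such that every non-compact arithmetic hyperbolic 3-orbifold of volume $V$ has a fibered cover of degree at most $\exp(C\log^{11}(V+2))$.
\end{cor}

Arithmetic enters only through Chu's theorem, which places all the Bianchi groups in one RAAG at bounded index, and through a volume bound. The rest is a general answer to Question \ref{ques: main}. Call a RAAG $A$ \emph{$K$-colorable} if its standard generators can be colored with $K$ colors so that no two of the same color commute. Let $k$ be a field. The \emph{size} of a matrix over $kA$ is its number of rows and columns plus the sum of the word lengths of all the group elements occurring in its entries. The Betti numbers $b_i^{(2)}(\Gamma;k)$ are recalled in Section \ref{sec: prelim}; for $k=\Q$ they are the usual $L^2$-Betti numbers.

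\begin{theorem}\label{thm: general}
Let $A$ be a finitely generated $K$-colorable RAAG. There is a constant $C=C(A)$ with the following property. Let $\Gamma\leq A$ be nontrivial, let $n\geq1$, and let
\[ F_{n+1}\to F_n\to\dots\to F_0\to k\to 0 \]
be exact, where the $F_i$ are finitely generated free $k\Gamma$-modules and the matrices of the maps between them have total size at most $t$, with $t\geq3$. Suppose that $b_i^{(2)}(\Gamma;k)=0$ for $i\leq n$. Then $\Gamma$ has a subgroup of index at most
\[ \exp\big(C\log^{K+2}t\big) \]
which maps onto $\Z$ with kernel of type $\FP_n(k)$. In particular the kernel is finitely generated.
\end{theorem}

As in \cite{KiRFRS}, the proof passes repeatedly to initial terms of elements of a division ring containing $kA$. This is the algebraic counterpart of cutting a sutured manifold. There are three steps.

\begin{enumerate}
\item We attach to each element a \emph{crossing rank}. It bounds the number of orbits of hyperplanes that the support of the element can cross, and it does not increase on passing to an initial term. The definition adapts to RAAGs the finite-rank commutators of Connes and of Duchamp and Reutenauer \cite{DR}.
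\item We build a tower of covers in which the initial terms become monomials. One color at a time, the supports trace out graphs with boundedly many edges, and one cyclic cover doubles the girth of all these graphs. So each color needs only $O(\log t)$ covers. Doubling the girth is also the source of the quasi-polynomial bound in the work of Fenner, Gurjar and Thierauf on perfect matchings \cite{FGT}.
\item We show that it is enough to do this for the Dieudonn\'e determinant of one matrix. This step builds on the Newton polytopes of \cite{FL,KiNewton}. It uses the ineffective theorem of \cite{KiRFRS}, but only to verify a property of a cover that has already been constructed.
\end{enumerate}

We do not know whether the degree in Theorem \ref{thm: main} can be taken polynomial in $m$, or even bounded. We do not claim that the covers are regular or congruence.

Section \ref{sec: prelim} collects preliminaries. The three steps occupy Sections \ref{sec: rank}, \ref{sec: tower} and \ref{sec: novikov}. Theorems \ref{thm: main} and \ref{thm: general} and Corollary \ref{cor: noncompact} are proved in Section \ref{sec: pf of main}, and Section \ref{sec: cocompact} treats cocompact lattices.

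\section{Preliminaries}\label{sec: prelim}

\subsection{Right-angled Artin groups}
Fix a field $k$ and a finitely generated RAAG $A$ whose generators are colored by $1,\dots,K$ as above. Until Section \ref{subsec: geodesic}, $C$ denotes constants that depend only on $A$. The group $A$ is bi-orderable, linear over $\Z$, and residually finite rationally solvable (RFRS). We write $|g|$ for word length.

For a generator $x$, let $L_x$ be the subgroup generated by the other generators that commute with $x$. The hyperplanes of type $x$ in the universal cover of the Salvetti complex correspond to the cosets $aL_x$. The hyperplane $aL_x$ is dual to the edges from $al$ to $alx$ for $l\in L_x$. A geodesic word for $g$ crosses exactly the hyperplanes separating $1$ from $g$, once each.

Let $A_c$ be the subgroup generated by the generators of color at most $c$, and let $N_c$ be the kernel of the retraction $A\to A_c$. Thus $N_0=A$ and $N_K=1$. A subgroup is \emph{closed} if it is an intersection of finite-index subgroups. Each $N_c$ is closed, and by Marshall Hall's theorem so is every finitely generated subgroup of a free group.

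\subsection{The division ring}
Fix a bi-invariant order on $A$, and let $k((A))$ be the Malcev--Neumann division ring of series with well-ordered support. For $G\leq A$, let $\D(G)\subset k((G))$ be the division subring generated by $kG$, and put $\D=\D(A)$. Every $f\in\D$ has a support $\supp f\subset A$. The ring $\D(G)$ is the Hughes-free division ring of $kG$, and
\[ b_i^{(2)}(G;k)=\dim_{\D(G)}H_i(G;\D(G)). \]
See \cite[\S3]{OS} for its basic properties. By Jaikin-Zapirain \cite{JZ}, $\D$ is \emph{universal}: if $kA$ maps to a division ring $U$, then the rank over $U$ of any matrix over $kA$ is at most its rank over $\D$.

If $G'$ has finite index in $G$, then
\begin{equation}\label{eq: cosets}
\D(G)=\bigoplus_{s\in G'\backslash G}\D(G')s .
\end{equation}
In particular, for $H$ of finite index in $A$, an element lies in $\D(H)g$ exactly when its support lies in $Hg$. Matrices act on row vectors. An $n\times n$ matrix $B$ over $\D$ gives a left $\D(H)$-linear endomorphism of $\D^n$, whose matrix in a basis of coset representatives we denote by $B_H$. If $B$ has entries in $kA$, then $B_H$ has entries in $kH$.

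\subsection{Initial terms}
Let $H\leq A$ be finitely generated, and let $N$ be a normal subgroup with $H/N$ free abelian. The ring
\[ R(H,N)=\bigoplus_{Ng\in H/N}\D(N)g \]
is an Ore domain with division ring of fractions $\D(H)$. A character $\chi\colon H\to\R$ that vanishes on $N$ grades this ring. For $p\neq0$, let $v_\chi(p)$ be the lowest degree occurring in $p$, and let $\ini_\chi p$ be the part of $p$ of that degree. Both extend multiplicatively to $\D(H)^\times$, independently of $N$, and $v_\chi$ is a valuation.

Call the elements of $\D(\ker\chi)g$ \emph{homogeneous} of degree $\chi(g)$. Then $\ini_\chi f$ is the unique homogeneous element with $v_\chi(f-\ini_\chi f)>v_\chi(f)$. If $\chi$ is integral, iteration gives the \emph{$\chi$-expansion} $f=\sum_{j\geq j_0}b_j$, with $b_j$ homogeneous of degree $j$. This embeds $\D(H)$ in the ring of all such series.

Writing $f$ as a fraction shows that $\chi\mapsto v_\chi(f)$ is a difference of two functions, each a minimum of finitely many integral linear functions, and that
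\begin{equation}\label{eq: lex}
v_{T\varphi+\chi}(f)=Tv_\varphi(f)+v_\chi(\ini_\varphi f)\qquad\text{for all large }T.
\end{equation}
If $H'$ has finite index in $H$ and $f=\sum f_ss$ as in \eqref{eq: cosets}, then a common left denominator for the components $f_s$ gives
\begin{equation}\label{eq: components}
v_\chi(f)=\min_s\big(v_\chi(f_s)+\chi(s)\big).
\end{equation}
Hence expansions can be computed componentwise.

If $H$ has finite index in $A$ and $\supp f\subset Hg$, we put $\ini_\chi f=\ini_\chi(fg^{-1})g$. This does not depend on the representative $g$.

\begin{lemma}\label{lem: support}
Let $H$ have finite index in $A$, let $\Lambda\leq H$ be closed, and let $\chi$ be a character of $H$. If $\supp f\subset\Lambda g$, then $\supp(\ini_\chi f)\subset\Lambda g$.
\end{lemma}

\begin{proof}
Let $H'$ be a finite-index subgroup of $H$ containing $\Lambda$. Then $fg^{-1}\in\D(H')$, and its initial term is the same in $\D(H')$ as in $\D(H)$. So $\ini_\chi f$ is supported in $H'g$. Now intersect over all $H'$.
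\end{proof}

\subsection{Novikov rings}
For $\varphi\colon H\to\Z$, the Novikov ring $\Nov(H,\varphi)$ consists of the series $\sum_{j\geq j_0}b_j$ with $b_j\in kH$ homogeneous of degree $j$. We use two known results. The first is due to Sikorav, Bieri--Renz and Schweitzer, and in this generality to Fisher.

\begin{theorem}[{\cite[\S\S5--6]{Fisher}}]\label{thm: sikorav}
Let $H$ be of type $\FP_n(k)$ and let $\varphi\colon H\to\Z$ be nonzero. If $H_i(H;\Nov(H,\pm\varphi))=0$ for both signs and all $i\leq n$, then $\ker\varphi$ is of type $\FP_n(k)$.
\end{theorem}

The second is Kielak's theorem for RFRS groups, applied to a complex with two terms. See \cite{KiRFRS} for $k=\Q$, and \cite[Appendix]{JZ} or \cite[Theorem 7.1]{OS} in general.

\begin{theorem}\label{thm: kielak}
If a square matrix $M$ over $kA$ is invertible over $\D$, then there are a finite-index subgroup $H\leq A$ and a character $\psi\colon H\to\Z$ such that $M_H$ is invertible over $\Nov(H,\psi)$.
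\end{theorem}

The conclusion passes to finite-index subgroups of $H$, and every $b\in\D$ is an entry of $M^{-1}$ for some such $M$ \cite[Ch.~4]{Cohn}. This gives the form that we need.

\begin{cor}\label{cor: kielak}
Let $H$ have finite index in $A$ and let $b\in\D(H)$. There are a finite-index subgroup $H'\leq H$ and a character $\psi\colon H'\to\Z$ such that the $\psi$-expansions of the components $b_s\in\D(H')$ have all their terms in $kH'$.
\end{cor}

\section{The crossing rank}\label{sec: rank}

\subsection{Definition}
For a generator $x$, consider the $\D$-bimodule $\Omega_x=\D\otimes_{\D(L_x)}\D$.

\begin{lemma}
There is a unique $k$-linear derivation $\partial_x\colon\D\to\Omega_x$ such that $\partial_xx=1\otimes x$ and $\partial_xy=0$ for the other generators $y$.
\end{lemma}

\begin{proof}
Uniqueness holds because two derivations agree on a division subring. Let $A'$ be generated by the generators other than $x$, and form the coproduct of rings
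\[ \Sigma=\D(A')*_{\D(L_x)}\D(L_x\times\langle x\rangle). \]
There are homomorphisms $kA\to\Sigma\to\D$. A coproduct of division rings is a free ideal ring. So $\Sigma$ has a universal division ring of fractions $U$, which is obtained from $\Sigma$ by universally inverting a set of square matrices \cite[Chs.~4, 5]{Cohn}. Both $U$ and $\D$ are generated as division rings by $kA$. By the two universal properties, every matrix over $kA$ has the same rank over both. Hence they are isomorphic over $kA$ \cite[Ch.~4]{Cohn}, and therefore over $\Sigma$.

A derivation is the same as a homomorphism $f\mapsto(f,\partial_xf)$ to the ring $\D\oplus\Omega_x$ in which $\Omega_x^2=0$. A matrix over this ring is invertible as soon as its image over $\D$ is. Define the homomorphism by $f\mapsto(f,0)$ on $\D(A')$, and by $x\mapsto(x,1\otimes x)$. The latter element commutes with $\D(L_x)$, so we obtain a homomorphism on the polynomial ring $\D(L_x)[x]$, and then on its ring of fractions $\D(L_x\times\langle x\rangle)$. The two maps combine to one on $\Sigma$, which extends to $U=\D$.
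\end{proof}

The \emph{rank} of an element of $\Omega_x$ is the least number of elementary tensors with that sum. It is unchanged by multiplication by nonzero elements of $\D$ on either side. The \emph{crossing rank} of $f\in\D$ is
\[ r(f)=\sum_x\operatorname{rank}\partial_xf . \]
The Leibniz rule gives $r(g)\leq|g|$ for $g\in A$.

\begin{lemma}\label{lem: pivots}
Let $B$ be a square matrix over $kA$ of size at most $t$ which is invertible over $\D$. After permuting its rows, $B=U_1\operatorname{diag}(f_1,\dots,f_n)U_2$, where $U_1,U_2$ are unitriangular over $\D$, $n\leq t$, and $r(f_i)\leq t$.
\end{lemma}

\begin{proof}
Permute the rows so that the leading principal submatrices $B_i$ are invertible. Gaussian elimination gives the factorization, and $f_i^{-1}$ is an entry of $B_i^{-1}$. The identity $\partial_x(B_i^{-1})=-B_i^{-1}(\partial_xB_i)B_i^{-1}$ shows that this entry has crossing rank at most $t$. The same identity for $1\times1$ matrices shows that $r(f_i)=r(f_i^{-1})$.
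\end{proof}

\subsection{Supports cross few hyperplanes}
Say that $f$ \emph{crosses} a hyperplane if the hyperplane separates $1$ from some element of $\supp f$.

\begin{prop}\label{prop: hull}
Let $G$ be any subgroup of $A$, and suppose that $\supp f\subset Gg$. Then the hyperplanes crossed by $f$ lie in at most $r(f)$ orbits of $G$.
\end{prop}

\begin{proof}
Fix $x$ and put $L=L_x$. For a series $u\in k((A))$, let $\pi_0(u)$ be its part supported in $L$. Let $\pi_+(u)$ be its part supported on the side of the hyperplane $L$ that contains $x$. Define an operator $\delta(f)$ on $k((A))$ by
\[ \delta(f)(u)=\pi_+(uf)-\pi_+(u)f . \]
The additive operators form a $\D$-bimodule by $(aTb)(u)=T(ua)b$, and $\delta$ is a derivation into it. Since $\pi_0$ commutes with right multiplication by $\D(L)$, there is a bimodule map $\Theta$ on $\Omega_x$ with $\Theta(a\otimes b)(u)=\pi_0(ua)b$. The derivations $\delta$ and $\Theta\circ\partial_x$ agree on the generators of $A$, so they are equal. If $\partial_xf=\sum_{i=1}^\rho a_i\otimes b_i$, it follows that the image of $\delta(f)$ lies in the left $k((L))$-span of $b_1,\dots,b_\rho$.

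Suppose that $f$ crosses $aL$. Then $\delta(f)(a^{-1})$ is $\pm a^{-1}$ times the part of $f$ supported beyond that hyperplane. So it is nonzero, and all its left $k((L))$-multiples are supported in $La^{-1}Gg$. Hyperplanes in different $G$-orbits give disjoint sets $La^{-1}Gg$, and hence linearly independent vectors. There are therefore at most $\rho$ orbits of type $x$.
\end{proof}

\subsection{Initial terms have no larger rank}

\begin{prop}\label{prop: monotone}
Let $H$ have finite index in $A$, let $\psi\colon H\to\Z$ be a character, and let $f\neq0$ be supported in $Hg$. Then $r(\ini_\psi f)\leq r(f)$.
\end{prop}

\begin{proof}
Fix $x$, and write $L=L_x$ and $\partial=\partial_x$. Put $N=\ker\psi$ and $R=R(H,N)$. We first construct a graded $R$-subbimodule of $\Omega_x$.

Let $a_j$ run through representatives of $H\backslash A/L$. Put $H_j=H\cap a_jLa_j^{-1}$ and $R_j=R(H_j,H_j\cap N)$. Every nonzero homogeneous element of $R_j$ is invertible, so $R$ has homogeneous bases $(u_{ji})_i$ and $(w_{jl})_l$ as a right and as a left $R_j$-module. Clearing denominators shows that these remain independent over $\D(H_j)$.

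The elements $u_{ji}a_j$, for all $j$ and $i$ together, are right independent over $\D(L)$. Indeed, in a linear relation, use \eqref{eq: cosets} to decompose the coefficient of $u_{ji}a_j$ along the cosets $(a_j^{-1}H_ja_j)s$ in $L$. The resulting terms are supported in the distinct cosets $Ha_js$, and each coset gives a relation among the $u_{ji}$ over $\D(H_j)$. In the same way the $a_j^{-1}w_{jl}$ are left independent.

Let $\Omega^d$ be the span of the tensors $ua_j\otimes a_j^{-1}w$ with $u,w\in R$ homogeneous of total degree $d$. Every $\xi\in\sum_d\Omega^d$ is uniquely of the form
\[ \xi=\sum_{j,i,l}u_{ji}\,\mu^j_{il}\,a_j\otimes a_j^{-1}w_{jl},\qquad \mu^j_{il}\in R_j , \]
and its rank is the sum of the ranks of the matrices $\mu^j$. In particular the sum of the $\Omega^d$ is direct. We claim:
\begin{equation}\label{eq: rank}
\text{if }\xi\in\textstyle\bigoplus_{e\geq d}\Omega^e,\text{ then its component in }\Omega^d\text{ has rank at most }\operatorname{rank}\xi .
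\end{equation}
The matrices of that component consist of the parts of the $\mu^j_{il}$ of degree $d-\deg u_{ji}-\deg w_{jl}$. Consider a nontrivial relation $\sum_l\mu^j_{il}c_l=0$ among some columns, with $c_l\in R_j$. Keep only the homogeneous terms of the $c_l$ whose degree minus $\deg w_{jl}$ is least. This gives a nontrivial relation among the same columns of the new matrix, which proves \eqref{eq: rank}.

For every $h\in A$, the element $(\partial h)h^{-1}$ is a sum of tensors $\pm a\otimes a^{-1}$, and these lie in $\Omega^0$. The elements of $\D(N)$ whose derivative lies in $\Omega^0$ form a division subring containing $kN$, which must be all of $\D(N)$. Hence $\partial$ maps the part of $R$ of degree $d$ into $\Omega^d$.

Now write $fg^{-1}=q^{-1}p=p'q'^{-1}$ with $p,q,p',q'\in R$, and put $\omega=(\partial g)g^{-1}\in\Omega^0$. By the Leibniz rule,
\[ q\,(\partial f)\,g^{-1}q'=(\partial p)q'-(\partial q)p'+p\,\omega\,q' . \]
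All three terms have degrees at least $d=v_\psi(pq')=v_\psi(qp')$. The component of degree $d$ is given by the same formula with $p,q,p',q'$ replaced by their initial terms. So it equals $(\ini_\psi q)\,\partial(\ini_\psi f)\,g^{-1}(\ini_\psi q')$, and \eqref{eq: rank} completes the proof.
\end{proof}

\section{The tower of covers}\label{sec: tower}

Let $X$ be a finite right $A$-set. A \emph{system} over $X$ is a family of nonzero elements $f_{z,i}\in\D$, for $z\in X$ and $1\leq i\leq n$, such that $zg$ is the same for all $g\in\supp f_{z,i}$. We use two operations on systems.
\begin{itemize}
\item[$\circ$] \emph{Cuts.} Let $\psi\colon X\times A\to\Z$ satisfy $\psi(z,gh)=\psi(z,g)+\psi(zg,h)$. Then $\psi(z,\cdot)$ is a character of the stabilizer of $z$. Replace each $f_{z,i}$ by its initial term for this character.
\item[$\circ$] \emph{Lifts.} Given a surjection $X'\to X$, $z'\mapsto z$, of finite $A$-sets, put $f_{z',i}=f_{z,i}$. This is allowed only when the result is a system over $X'$.
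\end{itemize}

\begin{theorem}\label{thm: tower}
Let $t\geq3$ and $n\leq t$, and let $f_1,\dots,f_n\in\D^\times$ have crossing rank at most $t$. Regard them as a system over a point. A finite sequence of cuts and lifts turns it into a system of elements of $k^\times A$ over a set with at most $\exp(C\log^{K+2}t)$ points.
\end{theorem}

By Proposition \ref{prop: monotone}, every element that arises has crossing rank at most $t$. We prove by induction on $c$ that one can reach a system such that
\begin{itemize}
\item[$(*_c)$] $A$ acts on $X$ through $A_c$, each support lies in a single coset of $N_c$, and $\log|X|\leq C\log^{c+2}t$.
\end{itemize}
The given system satisfies $(*_0)$, and $(*_K)$ is the theorem. For the rest of the section assume $(*_{c-1})$, and let a bar denote the image in $A_{c-1}$.

\subsection{Separating the letters}
A \emph{letter} is a pair $(x,a\bar L_x)$, where $x$ has color $c$ and $a\in A_{c-1}$. The group $A_{c-1}$ permutes the set $\E$ of letters, and so acts on the free group $F(\E)$. There is a homomorphism
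\[ A\to F(\E)\rtimes A_{c-1},\qquad g\mapsto(\lambda(g),\bar g), \]
with $\lambda(x)=(x,\bar L_x)$ for generators of color $c$ and $\lambda(y)=1$ for the others. Substituting $axa^{-1}$ for $(x,a\bar L_x)$ shows that $\lambda(g)$ and $\bar g$ determine the image of $g$ in $A_c$.

For $f$ in the system, let $\E_f$ be the set of letters in the reduced words $\lambda(g)$, $g\in\supp f$. A hyperplane $aL_y$ of $A$ determines the coset $\bar a\bar L_y$, which depends only on its $N_{c-1}$-orbit. If $y$ has color $c$ this is a letter, and if $y$ has smaller color it is a hyperplane of $A_{c-1}$. So Proposition \ref{prop: hull}, with $G=N_{c-1}$, has two consequences. First, $|\E_f|\leq t$. Second, the image in $A_{c-1}$ of a geodesic word for $g\in\supp f$ crosses at most $t$ distinct hyperplanes, and therefore stays within distance $t$ of the identity. Thus every letter of $\E_f$ has the form $(x,a\bar L_x)$ with $|a|\leq t$.

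Say that a finite quotient $Q$ of $A_{c-1}$ \emph{separates} a set of letters if distinct cosets $a\bar L_x$ in the set, for the same $x$, have distinct images in $Q$.

\begin{lemma}\label{lem: separate}
Every finite set of letters is separated by some finite quotient. There is one quotient $Q$ with $|Q|\leq(t|X|)^C$ which separates each of the sets $\E_f$.
\end{lemma}

\begin{proof}
Let $\rho_x\colon A_{c-1}\to\bar L_x$ be the retraction. If $a\bar L_x\neq a'\bar L_x$ and $u=a^{-1}a'$, then $w=u^{-1}\rho_x(u)\neq1$. Let $\pi$ be a homomorphism to a finite group which kills none of these $w$. Let $Q$ be the image of $A_{c-1}$ under the product of $\pi$ and all the $\pi\circ\rho_x$. The maps $\pi$ and $\pi\circ\rho_x$ agree on $\bar L_x$ but not on $u$, so $Q$ separates the cosets.

For the sets $\E_f$ there are at most $t^3|X|$ elements $w$, each of length at most $4t$. Fix a faithful integral representation of $A$, and multiply together one nonzero entry of each matrix $w-1$. The product has absolute value at most $\exp(Ct^4|X|)$, so it is not divisible by some prime of size $O(t^4|X|)$. Take $\pi$ to be reduction modulo that prime.
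\end{proof}

\begin{lemma}\label{lem: no new letters}
If $f'$ is obtained from $f$ by cuts and lifts, then $\supp f'$ lies in the same coset of $N_{c-1}$ as $\supp f$, and $\E_{f'}\subset\E_f$.
\end{lemma}

\begin{proof}
Let $\Lambda=\{h\in N_{c-1}:\lambda(h)\in F(\E_f)\}$, so that $\supp f\subset\Lambda g$ for $g\in\supp f$. By Lemma \ref{lem: support}, applied to the intersections of $\Lambda$ with the successive stabilizers, it is enough to show that $\Lambda$ is closed. Since $N_{c-1}$ is closed, we need only separate $\Lambda$ from an element $h\in N_{c-1}\setminus\Lambda$. Take a finite quotient $Q'$ separating $\E_f$ together with the letters of $\lambda(h)$. Reducing letters to $Q'$ turns $\lambda$ into a homomorphism from $\ker(A\to Q')$ to a free group. It sends $\Lambda$ into a finitely generated free factor which does not contain the image of $h$.
\end{proof}

Lift the system to $X_0=X\times Q$, with $Q$ as in Lemma \ref{lem: separate}. For $z\in X_0$, let $\lambda_z(g)$ be obtained from $\lambda(g)$ by replacing each letter $(x,a\bar L_x)$ with the pair $(x,za\bar L_x)$, whose second entry is an orbit in $X_0$. This replacement is injective on each $\E_f$. Also $\lambda_z(gh)=\lambda_z(g)\lambda_{zg}(h)$.

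\subsection{Doubling the girth}
Let $Y_0$ be the rose whose edges are the pairs $(x,z\bar L_x)$, so that $\lambda_z(g)\in\pi_1Y_0$. A covering graph $Y\to Y_0$, not necessarily connected, gives an $A_c$-set
\[ X_Y=X_0\times V(Y),\qquad (z,v)g=(zg,\,v\lambda_z(g)). \]
Consider a system over $X_Y$, for finite $Y$, and a point $\zeta=(z,v)$. The reduced words $\lambda_z(g)$ with $g\in\supp f_{\zeta,i}$ spell paths in $Y$ that start at $v$ and have a common endpoint. Let $I_{\zeta,i}\subset Y$ be the union of these paths. The \emph{girth} of the system is the least length of an embedded cycle in any $I_{\zeta,i}$, and is infinite if all of them are trees. Its \emph{load} is the largest number of pairs $(\zeta,i)$ for which $I_{\zeta,i}$ contains a given edge of $Y$.

\begin{prop}\label{prop: round}
Suppose that the system has girth at least $\gamma$ and load at most $\ell$, where $\ell\geq1$. By cuts and one lift we can reach a system over $X_{Y'}$, where $Y'\to Y$ has degree at most $2t^2\ell$, with girth at least $2\gamma$ and load at most $t\ell$. Each of its graphs has at most $t$ edges.
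\end{prop}

\begin{proof}
For each edge $e$ of $Y$ in turn, cut by the cocycle which counts signed passages through $e$. The graphs $I=I_{\zeta,i}$ can only shrink. This follows from Lemma \ref{lem: support}, applied to the preimage of $\pi_1(I,v)$ in the stabilizer of $\zeta$. The same lemma, applied to the kernels of the characters, shows that once a cocycle is constant on a support it remains so. After these cuts, therefore, the paths that make up each $I$ all define the same $1$-chain.

Let $\tilde Y\to Y$ be the cover with group $\Z^{E(Y)}$ which records the $1$-chain of a path. Lift the paths of $I$ to $\tilde Y$ from a vertex $\tilde v$, and let $\tilde I$ be the union of the lifts. They have a common endpoint, so $\supp f_{\zeta,i}$ lies in one coset of the stabilizer $G$ of $(z,\tilde v)\in X_{\tilde Y}$. A hyperplane $aL_x$ of color $c$ determines an edge of $\tilde Y$, namely the one traversed by $x$ from $(z,\tilde v)a$. This edge depends only on the $G$-orbit of the hyperplane, and every edge of $\tilde I$ arises from a hyperplane crossed by $f_{\zeta,i}$. By Proposition \ref{prop: hull}, $\tilde I$ has at most $t$ edges.

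An embedded cycle in $\tilde I$ projects to a closed path in $I$ without backtracking whose $1$-chain is zero. The image of this path contains an embedded cycle, and every edge of the image is traversed at least twice. So $\tilde I$ has girth at least $2\gamma$.

It remains to find a small cover in which all the graphs $\tilde I$ embed. Choose a prime $p$ with $t^2\ell<p\leq2t^2\ell$. A function $w\colon E(Y)\to\Z/p$ defines a cover $Y'\to Y$ of degree $p$, which is covered by $\tilde Y$. Two distinct vertices of $\tilde I$ over the same vertex of $Y$ differ by a nonzero $1$-cycle $\sigma$ supported in $I$. Its coefficients have absolute value at most $t<p$. The two vertices have distinct images in $Y'$ provided that $w(\sigma)\neq0$.

There are at most $t^2$ such conditions for each $(\zeta,i)$, so each edge of $Y$ occurs in at most $t^2\ell$ conditions. Order the edges and choose the values $w(e)$ one after another. Each condition whose last edge is $e$ excludes exactly one value of $w(e)$, so a value is always available.

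Lift the system to $X_{Y'}$. Every new graph is an embedded copy of some $\tilde I$, which gives the bounds on girth and on the number of edges. A given edge of $Y'$ lies in at most $t$ of the $p$ copies of $\tilde I$, and in none unless its image lies in $I$. So the load is at most $t\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: tower}]
The system over $X_0=X_{Y_0}$ has girth at least $1$ and load at most $t|X_0|$. Apply Proposition \ref{prop: round} $J$ times, where $J$ is least with $2^J>t$. All the graphs are then trees. Reduced paths in a tree are determined by their endpoints, so $\lambda_z$ is constant on the support of each $f_{(z,v),i}$. By Lemma \ref{lem: no new letters} and the choice of $Q$, so is $\lambda$. Hence each support lies in one coset of $N_c$.

Each of the $J$ covers has degree at most $2t^{J+2}|X_0|$, and $|X_0|\leq(t|X|)^C$. The final set $X'$ therefore satisfies
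\[ \log|X'|\leq C\log t\,\big(\log|X|+\log^2t\big), \]
which proves $(*_c)$.
\end{proof}

\section{From determinants to Novikov rings}\label{sec: novikov}

\begin{theorem}\label{thm: matrix}
Let $B$ be a square matrix over $kA$ of size at most $t$, where $t\geq3$, which is invertible over $\D$. There are a subgroup $H\leq A$ of index at most $\exp(C\log^{K+2}t)$ and a character $\varphi\colon H\to\Z$ such that $B_H$ is invertible over $\Nov(H,\varphi)$.
\end{theorem}

In this section all the groups $H$ and $H'$ have finite index in $A$.

\subsection{Valuations of determinants}
For an invertible matrix $M$ over $\D(H)$, define a function on $H^1(H;\R)$ by
\[ F_M(\chi)=v_\chi(\det M), \]
where $\det$ is the Dieudonn\'e determinant. This function is continuous, positively homogeneous, and linear on each of finitely many rational cones. Its derivative at $\varphi$ is
\[ d_\varphi F_M(\chi)=F_M(T\varphi+\chi)-F_M(T\varphi)\qquad(T\text{ large}). \]
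If $\det M$ is represented by $f\in\D(H)^\times$, then $d_\varphi F_M(\chi)=v_\chi(\ini_\varphi f)$ by \eqref{eq: lex}. For $H'\leq H$ we write $M_{H'}$ for the restriction of scalars to $\D(H')$.

\begin{lemma}\label{lem: restrict}
Let $H'\leq H$ and $\varphi\colon H\to\Z$.
\begin{enumerate}
\item $F_{M_{H'}}(\varphi)=[H:H']\,F_M(\varphi)$.
\item If $M$ has one nonzero entry in each row, and $M^0$ is the matrix of the $\varphi$-initial terms of its entries, then $d_\varphi F_{M_{H'}}=F_{M^0_{H'}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Unitriangular and permutation matrices contribute nothing, so we may assume that $M$ is a $1\times1$ matrix $f$. Write $f=(1+w)f^0$ with $f^0=\ini_\varphi f$ and $v_\varphi(w)>0$. Let $s_i$ be representatives of $H'\backslash H$.

By \eqref{eq: components}, the $(i,j)$ entry of $w_{H'}$ has valuation greater than $\varphi(s_i)-\varphi(s_j)$. Gaussian elimination on $I+w_{H'}$ preserves this property, so the determinant is represented by an element with initial term $1$. The $(i,j)$ entry of $f^0_{H'}$ is homogeneous of degree $\varphi(s_i)+v_\varphi(f)-\varphi(s_j)$. Elimination preserves this as well, so the determinant is represented by a homogeneous element of degree $[H:H']\,v_\varphi(f)$. Both statements follow.
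\end{proof}

The next lemma is a local form of Kielak's results on Newton polytopes \cite{KiNewton}. We include a proof.

\begin{lemma}\label{lem: kink}
Let $M$ be a square matrix over $kH$ which is invertible over $\D(H)$, and let $\varphi,\psi\colon H\to\Z$. Then
\[ d_\varphi F_M(\psi)+d_\varphi F_M(-\psi)\leq0 . \]
If equality holds, then every term in the $\varphi$-expansion of an entry of $M^{-1}$ is a finite sum of $\psi$-homogeneous elements.
\end{lemma}

\begin{proof}
Let $R=R(H,\ker\varphi\cap\ker\psi)$, graded by $\varphi$. Its part $R_0$ of degree zero is a division ring or a skew Laurent polynomial ring over one, and so has a Euclidean algorithm. We may perform elementary row operations over $R$ and multiply rows by elements of $H$. These operations are invertible over $R$ and change $F_M$ by linear functions.

Multiply the rows by elements of $H$ so that the lowest degree in each is zero. Then $F_M(\varphi)\geq0$. By row operations over $R_0$, put the part $M_0$ of degree zero in echelon form. If $M_0$ has a zero row, normalize the rows again, which lowers the integer $F_M(\varphi)$. So after finitely many repetitions $M_0$ is triangular with nonzero diagonal entries $e_i\in R_0$.

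Now $M=(I+W)M_0$, where the entries of $W$ have positive valuation. Hence $d_\varphi F_M(\chi)=\sum_iv_\chi(e_i)$. We have $v_\psi(e_i)+v_{-\psi}(e_i)\leq0$, with equality only if $e_i$ is a unit of $R_0$. This proves the inequality. In the case of equality $M_0$ is invertible over $R_0$, and a geometric series gives an expansion of $M^{-1}$ with all terms in $R$.
\end{proof}

The inequality says that $F_M$ is concave on every rational line, so it is concave. Thus
\[ F_M(\chi)=\min_{p\in P}\chi(p) \]
for a rational polytope $P=P(M)\subset H_1(H;\R)$. The derivative $d_\varphi F_M$ is the function associated in this way to the face of $P$ on which $\varphi$ is least. We call this the \emph{$\varphi$-face}.

\subsection{Proof of Theorem \ref{thm: matrix}}
Apply Theorem \ref{thm: tower} to the elements $f_i$ of Lemma \ref{lem: pivots}. Choose a point of the last set, let $H$ be its stabilizer, and restrict each system to the orbit of the image of that point. The index of $H$ is as required.

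A system over $G\backslash A$ defines a left $\D(G)$-linear endomorphism of $\D^n$. It multiplies the part of the $i$th coordinate supported in the coset $z$ on the right by $f_{z,i}$. Its matrix has one nonzero entry in each row. A lift does not change the endomorphism, and a cut replaces the entries of the matrix by their initial terms for a character of $G$. In particular all these endomorphisms are invertible. Let $\varphi_1,\dots,\varphi_q$ be the restrictions to $H$ of the characters of the successive cuts.

Let $H'\leq H$. The first system has the same determinant as $B$, up to sign, over every $\D(H')$. By Lemma \ref{lem: restrict}(2), the function
\[ d_{\varphi_q}\cdots d_{\varphi_1}F_{B_{H'}} \]
is the one associated to the last system. The matrix of that system over $\D(H')$ has one nonzero entry in each row, lying in $k^\times H'$, so the function is linear. In other words, if we take the $\varphi_1$-face of $P(B_{H'})$, then the $\varphi_2$-face of that, and so on, we end at a single point.

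For $H'=H$ this point is a vertex $p$ of $P(B_H)$. Choose an integral character $\varphi$ of $H$ whose face is $\{p\}$. By Lemma \ref{lem: restrict}(1), the map $H_1(H';\R)\to H_1(H;\R)$ sends $P(B_{H'})$ onto $[H:H']\,P(B_H)$. So the $\varphi$-face of $P(B_{H'})$ and the iterated face above are both equal to the preimage of $[H:H']\,p$ in $P(B_{H'})$. We conclude that
\begin{equation}\label{eq: linear}
d_\varphi F_{B_{H'}}\text{ is linear for every finite-index subgroup }H'\leq H .
\end{equation}

Let $b$ be a term in the $\varphi$-expansion of an entry of $B_H^{-1}$. We must show that $b\in kH$. Choose $H'$ and $\psi$ for $b$ as in Corollary \ref{cor: kielak}. The components over $\D(H')$ of the entries of $B_H^{-1}$ are entries of $B_{H'}^{-1}$. So by \eqref{eq: components}, each component $b_s$ is a term in the $\varphi$-expansion of an entry of $B_{H'}^{-1}$. By \eqref{eq: linear} and Lemma \ref{lem: kink}, the $\psi$-expansion of $b_s$ has finitely many terms. These terms lie in $kH'$, so $b_s\in kH'$ and $b\in kH$. \qed

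\section{Proof of Theorem \ref{thm: main}}\label{sec: pf of main}

\subsection{Subgroups of right-angled Artin groups}

\begin{proof}[Proof of Theorem \ref{thm: general}]
The complex $\D(\Gamma)\otimes F_*$ is exact in degrees at most $n$. Starting with $F_0'=0$, we can therefore split the basis of each $F_i$ to get $F_i=F_i'\oplus F_i''$ so that the components
\[ F_{i+1}'\to F_i\to F_i''\qquad(0\leq i\leq n) \]
become isomorphisms over $\D(\Gamma)$. Conversely, for any coefficients over which these maps are isomorphisms, the homology vanishes in degrees at most $n$. Indeed, a cycle is homologous to one in $F_i'$, and a cycle in $F_i'$ is zero.

Let $M$ be the block sum of the matrices of these maps. Let $M^*$ be obtained from $M$ by transposing and applying $g\mapsto g^{-1}$. This involution makes $\D^{\mathrm{op}}$ a division ring over $kA$ in which $M^*$ is invertible, so $M^*$ is invertible over $\D$ by universality. Apply Theorem \ref{thm: matrix} to $M\oplus M^*$. The involution exchanges the Novikov rings of $\varphi$ and $-\varphi$, so $M_H$ is invertible over both.

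Put $\Gamma'=\Gamma\cap H$. The matrix $M_H$ is block diagonal, and the block for the cosets meeting $\Gamma$ is the restriction of scalars of $M$ from $k\Gamma$ to $k\Gamma'$. Discarding the terms outside $\Gamma'$ from an inverse of this block gives an inverse over $\Nov(\Gamma',\pm\varphi)$. Hence $H_i(\Gamma';\Nov(\Gamma',\pm\varphi))=0$ for $i\leq n$. The restriction of $\varphi$ to $\Gamma'$ is nonzero, because $H_0(\Gamma';k\Gamma')\neq0$. Theorem \ref{thm: sikorav} finishes the proof.
\end{proof}

\subsection{Totally geodesic submanifolds}\label{subsec: geodesic}

\begin{theorem}\label{thm: geodesic}
Let $\Lambda\leq\Isom(\H^N)$ be a torsion-free lattice which embeds in a finitely generated $K$-colorable RAAG. There is a constant $C$ with the following property. Suppose that $\Gamma\leq\Lambda$ preserves a totally geodesic subspace $\Pi$ of dimension at least $3$ and that $\Pi/\Gamma$ has finite volume $V$. Then $\Gamma$ has a subgroup of index at most $\exp(C\log^{K+2}(V+2))$ which maps onto $\Z$ with finitely generated kernel.
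\end{theorem}

\begin{proof}
The $L^2$-Betti numbers of $\Gamma$ vanish in degrees $0$ and $1$. By Theorem \ref{thm: general}, it suffices to find a simply connected $2$-complex with a free $\Gamma$-action whose boundary matrices have size $O(V^2)$. Implied constants depend only on $\Lambda$ and its embedding.

Choose a $\Lambda$-invariant family of open horoballs, at mutual distances at least $1$, whose complement $\Xi$ is cocompact. Put $\Pi_0=\Pi\cap\Xi$. The horoballs meet $\Pi$ in balls and horoballs, whose boundaries are simply connected. So $\Pi_0$ is connected and simply connected. Fix $\varepsilon>0$, independent of $\Pi$, so small that nontrivial elements of $\Lambda$ move points of $\Xi$ by more than $100\varepsilon$, and that points of $\Pi_0$ at distance at most $3\varepsilon$ are joined in $\Pi_0$ by a path of length at most $10\varepsilon$.

Take as vertices a maximal $\Gamma$-invariant $\varepsilon$-separated subset of $\Pi_0$. It has $O(V)$ orbits. Join vertices at distance at most $3\varepsilon$, and attach a $2$-cell to each embedded cycle of diameter at most $30\varepsilon$. There are $O(V)$ orbits of cells, each with boundedly many faces.

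This complex is simply connected. Given an edge loop, replace its edges by short paths in $\Pi_0$ and fill the result with a disc in $\Pi_0$. Triangulate the disc finely and move each of its vertices to a nearest vertex of the complex. This writes the loop as a product of conjugates of loops of diameter at most $30\varepsilon$.

After conjugating in $\Lambda$, we may assume that some vertex $o$ lies in a fixed compact set. Choose a connected set of orbit representatives for the vertices containing $o$, and representatives for the other cells which meet that set. If $\gamma$ occurs in a boundary matrix, then $o$ and $\gamma o$ are joined by $O(V)$ edges. Since $\Lambda$ acts properly and cocompactly on $\Xi$, the word length of $\gamma$ in $\Lambda$ is $O(V)$, and so is its length in the RAAG.
\end{proof}

\subsection{The Bianchi groups}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The level $2$ congruence subgroup $W$ of $\mathrm{O}^+(6,1;\Z)$ is the reflection group of a right-angled polytope with $27$ facets \cite{ERT}. The facets can be colored with $9$ colors so that adjacent ones differ \cite{IMM}. The commutator subgroup $\Lambda$ of $W$ has index $2^{27}$. It is the fundamental group of the union of those faces of $[0,1]^{27}$ whose directions commute pairwise in $W$. Identifying $0$ with $1$ maps this complex by a local isometry to the Salvetti complex of the same graph. So $\Lambda$ embeds in a $9$-colorable RAAG.

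By \cite{Chu}, $\PSL(2,\mathcal{O}_m)$ has a subgroup $\Delta_m$ of index at most $120$ which embeds in $W$, preserving a totally geodesic copy of $\H^3$ on which it acts in the standard way. By Humbert's formula, $\Delta_m\cap\Lambda$ has covolume $O(m^{3/2})$. Apply Theorem \ref{thm: geodesic} with $K=9$. The corresponding cover fibers by Stallings' theorem \cite{St}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: noncompact}]
We may assume that the orbifold is orientable. By Borel's description of maximal arithmetic groups \cite[Ch.~11]{MR}, its group $\Gamma$ lies in a lattice $\Gamma^+$ of the following kind. For some $m$, some maximal order $\mathcal{M}$ of $M_2(\Q(\sqrt{-m}))$ and some finite set $S$ of primes, $\Gamma^+$ contains the norm one group $\Gamma^1$ of an Eichler order of level $S$ in $\mathcal{M}$. The index is at most $2^{|S|+1}h$, where $h=O(m)$ is the class number. The covolume of $\Gamma^1$ is comparable to $m^{3/2}\prod_{\mathfrak p\in S}(N\mathfrak p+1)$. Hence
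\[ m^{1/2}\prod_{\mathfrak p\in S}\frac{N\mathfrak p+1}{2}=O(V), \]
and so $m$, $2^{|S|}$ and $[\Gamma:\Gamma\cap\Gamma^1]$ are bounded by polynomials in $V$.

The order $\mathcal{M}$ is conjugate to $\operatorname{End}(\mathcal{O}_m\oplus J)$ for an ideal $J$ of norm $O(\sqrt m)$. It follows that a subgroup of $\Gamma$ of index polynomial in $V$ is conjugate into $\Delta_m\cap\Lambda$. Apply Theorem \ref{thm: geodesic} and Stallings' theorem to it.
\end{proof}

\section{Cocompact examples}\label{sec: cocompact}

\subsection{A family of Kleinian groups}
For a prime $m\equiv-1\pmod 8$, let $Q'_m=-mx_1^2+x_2^2+x_3^2+x_4^2$. The groups $\SO^+(Q'_m;\Z)$ are pairwise incommensurable cocompact Kleinian groups \cite{ALR}.

\begin{cor}
There is a constant $C$ such that, if $V_m$ is the volume of $\H^3/\SO^+(Q'_m;\Z)$, then this orbifold has a fibered cover of degree at most $\exp(C\log^7(V_m+2))$.
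\end{cor}

\begin{proof}
By \cite[\S5]{Chu}, a subgroup of bounded index embeds in the level $2$ congruence subgroup of $\mathrm{O}^+(4,1;\Z)$ and preserves a hyperplane. This congruence subgroup is the reflection group of a right-angled polytope with a $5$-coloring \cite{ERT,IMM}. Argue as for Theorem \ref{thm: main}.
\end{proof}

\subsection{Higher dimensions}
When the ambient lattice is cocompact, the kernel in Theorem \ref{thm: geodesic} can be given stronger finiteness properties.

\begin{cor}
In Theorem \ref{thm: geodesic}, suppose that $\Lambda$ is cocompact, let $d=\dim\Pi$, and let $k$ be any field. The kernel can be taken of type $\FP(k)$ if $d$ is odd, and of type $\FP_{d/2-1}(k)$ if $d$ is even.
\end{cor}

\begin{proof}
Use the nerve of the cover of $\Pi$ by the balls of radius $2\varepsilon$ about the vertices chosen in that proof. It is contractible, and its boundary matrices have size $O(V^2)$ for the same reason as before. By Chen \cite[Theorem 1.1]{Chen}, a hyperbolic $d$-manifold of finite volume with virtually RFRS fundamental group has $b_i^{(2)}(\,\cdot\,;k)=0$ whenever $2i\neq d$. In characteristic zero this is classical. Apply Theorem \ref{thm: general} with $n=d$ if $d$ is odd, and with $n=d/2-1$ if $d$ is even.
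\end{proof}

\end{document}
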